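\documentclass{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{remark}{Remark}

\newcommand{\CP}{\mathbb{CP}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}

\title{Botany of Genus $2$ Fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Geography asks which Chern numbers are realized by genus $2$ fibrations, and botany asks which $4$-manifolds realize them.
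We solve the botany problem for minimal complex surfaces of general type with a genus $2$ fibration over $\CP^1$ in the region $\chi_h\ge 7$, $c_1^2\le 3\chi_h-6$.
Homeomorphic surfaces in this region are diffeomorphic, and their canonical symplectic forms are symplectomorphic.
Above the Noether line the manifold is determined by $\chi_h$ and $c_1^2$ alone, although a quarter of these points carry two deformation classes of fibrations.
This gives the smooth and canonical symplectic classification of all minimal surfaces of general type with $b_1=0$, $\chi_h\ge12$ and $c_1^2<\frac83(\chi_h-4)$.
It extends the recent solution of the Horikawa problem from the Noether line to a two-dimensional sector of the geography.
\end{abstract}

\section{Introduction}
Building on work of Baykur and Korkmaz \cite{BK}, Nakamura showed that genus $2$ Lefschetz fibrations satisfy $2\chi_h-6\le c_1^2\le 6\chi_h-3$, and he filled most of this region with simply connected minimal examples \cite{Na}.
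The next question is how many manifolds lie over each point.
This is difficult even for holomorphic fibrations, because the Seiberg--Witten invariants of a minimal surface of general type record only its canonical class.

On the Noether line $c_1^2=2\chi_h-6$ the question is known as the Horikawa problem.
Horikawa found two deformation classes of homeomorphic surfaces whenever $16$ divides $c_1^2$, and asked whether they are diffeomorphic \cite{Ho1}.
This was recently answered positively by Akhmedov and Katzarkov \cite{AK}, and in the symplectic category by Akhmedov, Auroux and Katzarkov \cite{AAK}.
Pairs of deformation classes appear again on the next line $c_1^2=2\chi_h-5$ \cite{Ho2}, where the same question is discussed by Ciliberto and Pardini \cite{CiP}.
Our main result settles it on this line and throughout a sector.

\begin{thm}\label{main}
Let $X$ and $X'$ be minimal complex surfaces of general type, each with a genus $2$ fibration over $\CP^1$ and each satisfying
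\[\chi_h\ge 7,\qquad c_1^2\le 3\chi_h-6.\]
The following are equivalent.
\begin{enumerate}[label=(\roman*)]
\item $X$ and $X'$ are homeomorphic.
\item $X$ and $X'$ are diffeomorphic.
\item $X$ and $X'$ are symplectomorphic for their canonical symplectic forms.
\end{enumerate}
If $c_1^2(X)>2\chi_h(X)-6$, these hold exactly when $X$ and $X'$ have the same $\chi_h$ and $c_1^2$.
\end{thm}

No condition is placed on the singular fibers.
For a holomorphic Lefschetz fibration with $n$ non-separating and $s$ separating vanishing cycles, the second inequality says $n>8s$.
In most of this region a genus $2$ fibration exists automatically, so we also get a statement that does not mention fibrations.

\begin{thm}\label{all}
The conclusions of Theorem~\ref{main} hold for any two minimal complex surfaces of general type with $b_1=0$, $\chi_h\ge 12$ and $c_1^2<\frac83(\chi_h-4)$.
\end{thm}

On the Noether line we quote \cite{Ho1,AK,AAK}. Our contribution is the rest of the sector.
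We first show that fibrations with given invariants form at most two deformation classes, and that two occur only when $c_1^2\equiv\chi_h+1\pmod 4$.
We then write a member of each class as a symplectic sum of an elliptic surface and a ruled surface along a bisection.
The two sums have the same summands and differ by a twist of the gluing map.
Finally we use a reducible fiber to produce a sphere of square $-3$ in a degeneration of the bisection, and this sphere lets us undo the twist.
On the Noether line there is a parity obstruction when $c_1^2\equiv 8\pmod{16}$. A single reducible fiber removes it.

Several ingredients have earlier sources.
Components of moduli spaces of genus $2$ fibrations were studied by Horikawa and by Seiler \cite{Se}, and our count of classes overlaps with their work.
We prove it in full, from the structure theorem of Catanese and Pignatelli \cite{CP}, because we need it for arbitrary singular fibers.
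Our sums are modeled on the common non-normal degeneration of Horikawa surfaces found by Rana and Rollenske \cite{RR}.
The twist is an analogue of the Luttinger surgery in \cite{Au}.
Undoing a torus surgery with vanishing cycles is a standard idea, see for example \cite{Go2}.

\section{Background and Prior Results}
\subsection{Genus $2$ Fibrations and Conic Bundles}
By a genus $2$ fibration we mean a holomorphic map $f:X\to\CP^1$ from a smooth projective surface, whose general fiber is a connected curve of genus $2$ and whose fibers contain no exceptional spheres.
Define $m$ and $s$ by
\[\chi_h=m-1,\qquad c_1^2=2m+s-8.\]
If $f$ is a Lefschetz fibration, it has $s$ separating and $10m-2s$ non-separating vanishing cycles.
The inequality $c_1^2\le 3\chi_h-6$ becomes $s<m$.

The bundles $V_i=f_*\omega_{X/\CP^1}^{\otimes i}$, $i=1,2$, have ranks $2$ and $3$, and $\deg V_1=m$.
There is an effective divisor $\tau$ of degree $s$ on $\CP^1$ with
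\begin{equation}\label{triple}
S^2V_1\subset V_2\subset S^2V_1(\tau),\qquad V_2/S^2V_1\cong\OO_\tau.
\end{equation}
So $V_2$ amounts to a line in $S^2V_1$ chosen over the finite scheme $\tau$.

Take any triple $(V_1,\tau,V_2)$ as in \eqref{triple}.
The relation $x_0^2\cdot x_1^2=(x_0x_1)^2$ defines a section $q$ of $S^2V_2(-2m)$ which is nonzero on every fiber and whose discriminant has divisor $2\tau$.
It cuts out a conic bundle $\cC\subset\mathbb P(V_2)$.
Let $\cP\subset\cC$ be the finite set where all of $S^2V_1$ vanishes, and put
\[\cA=\big(S^3V_2/(q)\big)\otimes\OO(-2m-2s).\]
This is a bundle of rank $7$, and a section $\beta$ of $\cA$ cuts out a divisor $B$ on $\cC$.
The data $(V_1,\tau,V_2,\beta)$ are \emph{admissible} if $B$ misses $\cP$ and if both $\cC$ and its double cover branched over $B\cup\cP$ have at most rational double points.

\begin{prop}[Catanese--Pignatelli \cite{CP}]
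The relative canonical model of a genus $2$ fibration is the double cover defined by admissible data, and all admissible data arise in this way.
\end{prop}

Admissibility is an open condition, and the construction works in families.
By simultaneous resolution, a connected family of admissible data gives deformation equivalent surfaces.
A \emph{deformation class} of fibrations will mean a connected component of the space of admissible data.

\subsection{Symplectic Sums}
A \emph{gluing datum} consists of closed symplectic $4$-manifolds $(M_1,\omega_1)$ and $(M_2,\omega_2)$, symplectic embeddings of a closed connected oriented surface $D$ into both with the same total area, and a trivialization of the tensor product $N_1\otimes N_2$ of the normal bundles.

A \emph{K\"ahler degeneration} is a proper holomorphic map $\pi$ from a K\"ahler threefold to a disk, with the following properties.
It is a submersion off a smooth connected curve $D$, it has the local form $xy$ along $D$, and its central fiber consists of two smooth surfaces meeting in $D$.
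The central fiber is then a gluing datum, with trivialization given by the Hessian of $\pi$.

We need the following form of Gompf's symplectic sum \cite{Go1}.
We include a proof in order to keep track of the cohomology class.

\begin{prop}\label{sum}
Suppose that in each of two K\"ahler degenerations the K\"ahler class restricts to the canonical class of the general fiber.
If the central fibers are joined by a path of gluing data along which $[\omega_1]$ and $[\omega_2]$ are locally constant, then the general fibers are symplectomorphic.
\end{prop}

\begin{proof}
First take a datum in which $\omega_1$ and $\omega_2$ induce the same form $\omega_D$ on $D$.
Realize $N_i$ as the symplectic orthogonal of $TD$, choose tubular neighborhoods, and write the trivialization as $(x,y)\mapsto xy$.
Near the zero section of $N_1\oplus N_2$, the closed form $\Omega=p_1^*\omega_1+p_2^*\omega_2-p_D^*\omega_D$ restricts to $\omega_i$ on $N_i$.
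A complex structure on $D$ and connections preserving $xy$ give an almost complex structure $J$ for which $xy$ is holomorphic, and $\Omega$ tames $J$ on a small tube.

Let $\psi$ be a cutoff function supported in the tube and equal to $1$ near $D$.
Replace the part of $M_1\cup_D M_2$ in the tube by $\{xy=\eps\psi\}$.
For small $\eps\neq0$ the result $Z$ is symplectic, since it is $J$-holomorphic where $\psi=1$ and $C^1$-close to $M_1\cup M_2$ elsewhere.
Its symplectic class is pulled back from $[\omega_1\cup\omega_2]\in H^2(M_1\cup_DM_2;\RR)$.
By Moser's theorem $Z$ does not depend on the choices.

Next we show that the general fiber of a K\"ahler degeneration is the sum $Z$ of its central fiber.
Embed the tube in the threefold, taking $N_i$ into $M_i$, with the natural complex linear derivative along $D$.
The K\"ahler form then tames $J$ near $D$ and agrees with $\Omega$ on $N_1$ and $N_2$.
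Let $\rho$ be the distance to $D$.
Since $\pi$ vanishes on $N_1\cup N_2$ and has Hessian $xy$, we have
\[\pi-xy=O(\rho|x||y|),\qquad d(\pi-xy)=O(\rho^2),\]
while $|d(xy)|$ is comparable to $\rho$.

Deform $\{\pi=\eps\}$ linearly to $\{\pi=\eps\psi\}$.
Then interpolate linearly from $\pi$ to $xy$ and from the K\"ahler form to $\Omega$.
Take the tube small, and then $\eps$ small.
The intermediate manifolds have nearly complex tangent spaces where $\psi=1$ and are $C^1$-close to $M_1\cup M_2$ elsewhere, so they are symplectic.
The class stays constant because the tube retracts onto $N_1\cup N_2$.
So Moser's theorem applies.

Finally consider the given path, with parameter $\mu\in[0,1]$.
By Moser's theorem on $D$ we may assume that the two area forms agree for every $\mu$, without changing the endpoints.
We get a path of sums $(Z_\mu,\omega_\mu)$.
By Mayer--Vietoris, $[\omega_\mu]-[\omega_0]$ is the image of a class $\eta_\mu$ under
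\[H^1(D;\RR)\to H^2(M_1\cup_DM_2;\RR)\to H^2(Z_\mu;\RR).\]
The canonical class is locally constant and equals $[\omega_\mu]$ at both ends.
So we can choose $\eta_\mu$ smoothly with $\eta_0=\eta_1=0$.

Now compose the embedding $D\to M_2$ with the time-one map of a symplectic vector field on $D$, and carry the trivialization along its flow.
This changes $[\omega_1\cup\omega_2]$ by the image of the flux, up to sign.
Choose the vector field linearly in $\eta_\mu$ so as to cancel it.
The new path has the same endpoints and constant symplectic class, and Moser's theorem finishes the proof.
\end{proof}

\subsection{Canonical Forms and the Noether Line}
Catanese showed that a minimal surface of general type has a \emph{canonical symplectic form} in its canonical class, whose symplectomorphism type is invariant under deformation \cite{Ca}.
When $K$ is ample, it is given by any K\"ahler form in the class $K$.
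We also use the following results.

\begin{thm}[\cite{Ho1,AK,AAK}]\label{noether}
Minimal surfaces of general type with $c_1^2=2p_g-4$ and given $c_1^2$ form one deformation class if $8\nmid c_1^2$, and two otherwise.
If $c_1^2\equiv8\pmod{16}$, the two classes are not homeomorphic.
If $16\mid c_1^2$, they are diffeomorphic and their canonical forms are symplectomorphic.
\end{thm}

\begin{thm}[Beauville \cite{Be}, Xiao \cite{Xi}]\label{xiao}
If a minimal surface of general type has $c_1^2<3p_g-7$, then its canonical map has degree $2$ onto a ruled surface.
If a minimal surface of general type is birationally a double cover of a ruled surface, and has $\chi_h>11$ and $c_1^2<\frac83(\chi_h-4)$, then it has a pencil of genus $2$ curves.
\end{thm}

\section{Twisting a Bisection of an Elliptic Surface}\label{twisting}
In this section we fix $k\ge3$ and $1\le s\le 2k-1$.

\subsection{The Elliptic Surfaces}
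Let $\Delta$ be the negative section of the Hirzebruch surface $\FF_{2k}$.
Its complement is the total space of $\OO(2k)$.
Write $x$ for the fiber coordinate, $z=1/x$, and $t$ for a coordinate on the base.
We consider curves $C\subset\FF_{2k}$ defined by quartics
\[\varphi=cx^4+a_3x^3+a_2x^2+a_1x+a_0,\qquad \deg c=2k,\quad \deg a_j=(10-2j)k.\]
Such a curve meets $\Delta$ at the zeros of $c$.

A \emph{cluster} is a point together with a tangent direction transverse to the fiber.
Take local coordinates $(t,v)$ in which it is the origin with direction $v=0$.
Its ideal is $(v,t^2)^3$.
Give $t$ and $v$ weights $1$ and $2$.
An equation in this ideal is \emph{ordinary} if its part of weight $6$ is a nonzero multiple of $\prod_{i=1}^3(v-\alpha_it^2)$ with distinct $\alpha_i$.
The double cover $w^2=\varphi$ then has a simple elliptic singularity.
The blow up of $(t,v,w)$ with weights $(1,2,3)$ resolves it, also in families.
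The exceptional curve is a torus $T$ of square $-1$ with discrepancy $-1$, and the resolution lowers $\chi_h$ by one.

Given clusters in distinct fibers, let $\cV$ be the rank $5$ bundle on $\CP^1$ of quartics lying in all their ideals.
Let $\cQ\subset\cV$ be the subbundle where $c=a_3=0$.
We write $\cV\ge d$ if every summand of $\cV$ has degree at least $d$.

\begin{lem}\label{positive}
For $j\le 2k-1$ general clusters, $\cV/\cQ=\OO(2k)\oplus\OO(4k)$ and $\cQ\ge\min(6k-2j,\,8k-4j)\ge4$.
\end{lem}

\begin{proof}
The first claim holds because each ideal contains a monic cubic in $x$.
Let $U$ be the bundle of linear polynomials in $x$, with coefficients in $\OO$ and $\OO(2k)$, that lie in all the ideals $(v,t^2)$.
Locally $U$ is spanned by $v$ and $t^2$, while $\cQ$ is spanned by $t^2v^2$, $t^4v$ and $t^6$.
Hence $\cQ=S^2U\otimes\OO(6k-2j)$.

There is an extension $0\to\OO(2k-2j)\to U\to\OO\to0$.
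Its class is the image of the clusters, viewed as $1$-jets of sections of $\OO(2k)$, under the surjective connecting map to $H^1(\OO(2k-2j))$.
So $U\ge0$ if $j\le k$, and $U=\OO(k-j)^2$ for general clusters if $j>k$.
\end{proof}

Call $\varphi$ \emph{good} if it is ordinary at the clusters and if $C$ is smooth elsewhere and transverse to $\Delta$.
Let $\cF$ be the space of configurations of $s$ clusters off $\Delta$ with $H^1(\cV)=0$, together with a good quartic.
It is a Zariski open subset of a vector bundle over an irreducible variety, so it is connected.
It is nonempty by Lemma~\ref{positive} and Bertini's theorem.

For a point of $\cF$, let $E$ be the resolved double cover and let $D\subset E$ be the preimage of $\Delta$.
Then $E$ is an elliptic surface with $\chi_h=3k-s$, and we write $F$ for its fiber.
The curve $D=\{w^2=c\}$ is a bisection of genus $k-1$.
Its normal bundle is $p^*\OO(-2k)$, where $p:D\to\CP^1$ is the projection.
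The fiber over a cluster is $T_i+e_i$, where $e_i$ is an exceptional sphere with $T_i\cdot e_i=1$ and $D\cdot e_i=2$.
We have
\begin{equation}\label{KE}
K_E=(3k-2)F-\sum T_i=(3k-2-s)F+\sum e_i.
\end{equation}

\subsection{A Sphere of Square $-3$}
A \emph{smoothing} of a nodal curve in a K\"ahler surface replaces $xy=0$ near each node by $xy=\lambda\psi$, where $\psi$ is a cutoff function and $\lambda\ne0$ is small.
It is a symplectic surface.
If the K\"ahler surface and the nodal curve move in a holomorphic family, possibly losing some nodes, then their smoothings are joined by a path of symplectic pairs.

\begin{lem}\label{sphere}
The class $H=K_E+\frac23D$ is ample for every $(E,D)$ in $\cF$.
There is a path of symplectic pairs, all in the class $H$, from $(E,D)$ to the smoothing of a nodal curve with the following property.
One of its components is a smooth sphere of square $-3$ containing exactly two nodes, and the neck at either of these nodes is non-separating.
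\end{lem}

\begin{proof}
\emph{Moving a cluster onto $\Delta$.}
Take $s-1$ general clusters, and place the last one on $\Delta$ at $t=0$, with $v=z-t$.
For a quartic in $\cV$ the coefficient $c$ is divisible by $t^3$, which gives a surjection $\cV\to\OO(2k-3)$.
The kernel contains $t^6$ times the bundle of quartics with $c=0$ through the other $s-1$ clusters.
That bundle is $\ge 8$ by Lemma~\ref{positive}, so $\cV\ge2$.

We may therefore prescribe $\varphi$ on one more fiber $t=t_1$.
Make it the square of a quadratic with two distinct roots, neither on $\Delta$.
Since $\cV(-1)$ is globally generated, a general such $\varphi$ is ordinary at all clusters, defines a curve that is smooth elsewhere, and has $c/t^3$ with simple zeros away from $t=0$.

Let $E_0$ be the resolved double cover and let $D_0$ be the total transform of $\Delta$.
The fiber over $t_1$ consists of two spheres $S_1,S_2$ of square $-2$.
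They meet transversely at two points, and each meets $D_0$ once.
Let $T+e$ be the fiber over $0$.

Since $H^1(\cV)=0$, the quartic deforms as we move the last cluster to $v=z-t-\lambda$.
Near $T\cap e$ there are coordinates $(\rho,\theta)$ with $T=\{\rho=0\}$, $t=\rho\theta$ and $v=\rho^2\cdot\text{unit}$.
So there
\[z=\lambda+\rho(\theta+\rho\cdot\text{unit}).\]
Along the rest of $T$, the function $t$ is an equation for $T$, and $v$ is divisible by $t^2$.
Hence $D_0=A+T$, where $A$ is a smooth bisection of genus $k-2$ meeting $T$ transversely at one point.
For small $\lambda\ne0$ the curve $z=0$ smooths this node, and we are at a point of $\cF$.

\emph{Moving the blown up point.}
We have $A\cdot e=D_0\cdot e-T\cdot e=1$.
Blow down $e$ to a point $P_0$ of a surface $E'$.
Then $A$ becomes a smooth bisection $A'$, and $T$ becomes the smooth fiber through $P_0$.

For $P\in A'$, let $E_P$ be the blow up of $E'$ at $P$.
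Let $D_P$ be the union of the proper transforms of $A'$ and of the fiber through $P$.
These form a holomorphic family near $P_0$, near $P_1=A'\cap S_1$, and at general $P$, and $(E_{P_0},D_{P_0})=(E_0,D_0)$.
Move $P$ along a general path from $P_0$ to $P_1$.
Before the end of the path $D_P$ has a single node.
At the end it is a nodal curve $A+\hat S_1+S_2$, where the proper transform $\hat S_1$ has square $-3$, misses $A$, and meets $S_2$ twice.
This is the required sphere.

\emph{Ampleness.}
Write $(E,D)$ for any of the pairs above or any pair in $\cF$.
By \eqref{KE}, $H$ is an effective combination of $F$, the $e_i$ and $D$, with positive coefficient on $F$.
By Nakai's criterion it suffices to check that $H$ is positive on every irreducible curve.

This is clear for horizontal curves outside $D$.
We have $H\cdot e_i=\frac13$, and $H\cdot T_i=1$ whether or not $T_i$ lies in $D$.
Any other vertical curve outside $D$ has $K_E$-degree zero and meets $D$.
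For the remaining components of $D$, write $H=(K_E+D)-\frac13D$ and use adjunction.
The horizontal component has positive degree on $K_E+D$ and degree $-4k$ on $D$.
Finally $H\cdot\hat S_1=\frac13$ and $H\cdot S_2=\frac23$.
So we can choose K\"ahler forms in the class $H$ along the whole path.
\end{proof}

\subsection{Twists}
Give $(E,D)$ a K\"ahler form in the class $H$.
Consider loops of symplectic pairs based at $(E,D)$ along which the symplectic class is locally constant.
Such a loop has a monodromy, which is an automorphism of the normal bundle of $D$ defined up to isotopy.

Let $G\subset H^1(D;\ZZ)$ be the set of classes of maps $g:D\to U(1)$ for which multiplication by $g$ occurs as a monodromy.
This is a subgroup.
It is carried along paths of pairs, and in particular it is invariant under the monodromy of any loop.

\begin{lem}\label{twist}
Suppose that $D$ is the smoothing of a nodal curve which has a smooth sphere $S$ containing exactly two nodes as a component.
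Let $\zeta$ be the core of the annulus in $D$ that comes from $S$.
Then $(S^2+2)\,\mathrm{PD}[\zeta]\in G$.
\end{lem}

\begin{proof}
Rotating the smoothing parameter $\lambda$ once at one node gives a loop of symplectic surfaces.
Over the neck, the normal bundle is trivialized throughout the loop by the differential of $xy-\lambda\psi$.
In this trivialization the monodromy is a Dehn twist times the identity.
Both necks are parallel to $\zeta$, so we get two lifts of the same Dehn twist.

On $S=\{y=0\}$ the trivialization is given by the normal vector $x^{-1}\partial_y$, which has a simple pole at the node.
So the Euler number of the normal bundle over the annulus, relative to the two trivializations, is $N=S^2+2$.

Use coordinates $(r,\theta)$ on the annulus, with both angles below taken modulo $1$.
Let $\phi$ be the normal angle in the first trivialization, so that $\phi\pm N\theta$ is the angle in the second.
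Both lifts add $r\in[0,1]$ to $\theta$.
The first fixes $\phi$ and the second fixes $\phi\pm N\theta$.
Their quotient is therefore $\phi\mapsto\phi\pm Nr$, which is multiplication by a map of class $\pm N\,\mathrm{PD}[\zeta]$.
\end{proof}

\begin{thm}\label{flexible}
For every $(E,D)$ in $\cF$, the reduction map $G\to H^1(D;\ZZ/2)$ is surjective.
\end{thm}

\begin{proof}
Apply Lemma~\ref{twist} to the sphere of Lemma~\ref{sphere}.
Then $G$ contains the dual of a non-separating curve, so its image modulo $2$ is nonzero.

As $\cF$ is connected, we may assume that the clusters are general.
By Lemma~\ref{positive}, the linear map $\varphi\mapsto c$ from $H^0(\cV)$ to forms of degree $2k$ is onto.
The good quartics form a nonempty Zariski open set, so loops in $\cF$ induce every permutation of the $2k$ zeros of $c$.

The group $H^1(D;\ZZ/2)$ is naturally the group of even subsets of these zeros, modulo complements.
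Take a nonzero class, and a transposition exchanging an element of the subset with an element outside it.
The sum of the class and its image is a subset with two elements.
These subsets are all conjugate and generate the group.
So a nonzero invariant subgroup is everything.
\end{proof}

\section{Botany Findings}
\subsection{Restriction on the Deformation Classes}
Fix $0\le s<m$, and put
\[b=m+s,\qquad \delta=m-s\ge1,\qquad (a)_+=\max(a,0).\]
The triples \eqref{triple} form a smooth irreducible stack $\cS$.
It is smooth over the space of divisors $\tau$, with fibers of dimension $2s-4$.
Here $-4$ comes from $V_1$ and $2s$ from the line over $\tau$.
We will compare the codimension of loci in $\cS$ with the size of $H^1(\cA)$.

\medskip\noindent\emph{Sections of the conic bundle.}
A section $\Gamma$ of $\cC$ corresponds to a line subbundle $L\subset V_1$.
Let $\ell\subset W\subset V_2$ be the saturations of $L^2$ and $L\cdot V_1$.
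So $W$ consists of the linear forms vanishing on $\Gamma$, and $\ell$ defines the tangent line.
Define $\gamma$ and $\nu$ by
\[\deg V_2/W=b-\gamma,\qquad \deg W/\ell=b-\nu,\qquad\text{so that}\quad\deg\ell=\delta+\gamma+\nu.\]
In a local frame $y,y',y''$ with $y'\in W$ and $y''\in\ell$,
\[q=q_1yy''+q_2y'^2+q_3y'y''+q_4y''^2.\]
Here $q_1$ is a global section of a line bundle of degree $\nu$.
The discriminant is a multiple of $q_1^2q_2$ and has degree $2s$, so $0\le\nu\le s$.

Let $\tau'\le\tau$ be the largest divisor over which the line $V_2/S^2V_1$ lies in $L\cdot V_1$.
Then $V_2/W=(V_1/L)^2(\tau-\tau')$.
So $\Gamma$ misses $\cP$ exactly when $\tau'=\tau$, and
\begin{equation}\label{gamma}
\gamma=2\deg L-m+\deg\tau'.
\end{equation}

Filter $\cA$ by the order of vanishing along $\Gamma$.
The graded pieces are line bundles, of degrees $g_0,\dots,g_6$.
The first two are $(V_2/W)^3$ and $(V_2/W)^2\otimes W/\ell$, twisted by $\OO(-2b)$.
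The monomials $yy'^2$ and $y^2y''$ give nonzero maps into the third piece, and $yy'y''$ gives one into the fourth.
Hence
\begin{equation}\label{degrees}
g_0=b-3\gamma,\quad g_1=b-2\gamma-\nu,\quad g_2\ge\max(b-\gamma-2\nu,\ b-\gamma+\nu-2s),\quad g_3\ge\delta.
\end{equation}
A general fiber has six distinct branch points.
So for admissible data,
\begin{equation}\label{reduced}
g_0<0\quad\Longrightarrow\quad \Gamma\subset B\ \text{ and }\ g_1\ge0.
\end{equation}

Call a fibration \emph{special} if $\cC$ has a section with $\gamma\ge b/2$.
This is a closed condition, since the degree of $V_2/W$ can only drop in a limit.
For such a section, \eqref{reduced} forces $\gamma=b/2$ and $\nu=g_1=0$.
Then $\cC\to\CP^1$ is smooth along $\Gamma$, and the normal derivative of $\beta$ along $\Gamma$ vanishes nowhere.
So $\Gamma$ is a connected component of $B$ and persists under small deformations.
Being special is therefore also an open condition.

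In the special case $\Gamma$ misses $\cP$, so \eqref{gamma} gives $\gamma\equiv b\pmod2$.
Thus $4\mid b$.
It follows that $g_0=-b/2\le-2$, so special fibrations have $H^1(\cA)\ne0$.

\medskip\noindent\emph{Codimension estimates.}
Write $V_2=\bigoplus\OO(m+d_i)\,y_i$ with $d_1\ge d_2\ge d_3$, so that $d_1+d_2+d_3=s$.
Put $u=d_1-d_2$.
Call $y_1$ \emph{tangent} if the line $y_1=0$ is tangent to the general conic, that is, if $y_1$ is a degenerate binary form in $S^2V_1$ at the generic point.

\begin{lem}\label{codim}
The following loci in $\cS$ have at least the stated codimension.
\begin{enumerate}[label=(\alph*)]
\item $V_2$ has a given splitting type with $u\ge1$, and $y_1$ is not tangent: $2(u-1)$.
\item $\cC$ has a section with given $\gamma$: $\gamma-1$.
\item $V_2$ has a given splitting type, $y_1$ is not tangent, and $y_1=y_2=0$ is a section of $\cC$ with given $\gamma$: $\gamma-1+(u-1)_+$.
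\end{enumerate}
\end{lem}

\begin{proof}
It suffices to argue with $\tau$ fixed.

(a) Let $L_1\subset V_2$ be the summand spanned by $y_1$.
The sheaf $\mathfrak g=\mathcal End(V_1)(-\tau)$ maps $S^2V_1(\tau)$ into $S^2V_1$, so it acts on $V_2$.
Regluing by a class in $H^1(\mathfrak g)$ gives a first order deformation of the triple.
The subbundle $L_1$ persists along the locus.
So at a general point, a deformation tangent to the locus maps to zero in $H^1(\mathcal Hom(L_1,V_2/L_1))$.

The group $GL_2$ acts transitively on nondegenerate binary quadratic forms.
So $\mathfrak g\to\mathcal Hom(L_1,V_2/L_1)$ is generically surjective, and hence surjective on $H^1$.
The codimension is thus at least $h^1(\mathcal Hom(L_1,V_2/L_1))\ge2(u-1)$.

(b) Fix $\deg L$ and $\tau'$.
Pairs $L\subset V_1$ form a smooth irreducible stack of dimension $-(2\deg L-m+3)$.
Lines over $\tau$ that lie in $L\cdot V_1$ over $\tau'$ form a smooth irreducible variety of dimension $2s-\deg\tau'$.
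By \eqref{gamma} the total dimension is $(2s-4)-(\gamma-1)$.

(c) We may assume $u\ge 1$.
Repeat the argument of (a) inside the smooth stack of (b), with $W$ in place of $V_2$ and with the subsheaf of $\mathfrak g$ that preserves $L$.
This subsheaf maps generically onto $\mathcal Hom(L_1,W/L_1)$, because $L_1\neq\ell$.
So we gain $h^1(\OO(-u))=u-1$ further conditions.
\end{proof}

\begin{thm}\label{classes}
Fix $0\le s<m$.
The non-special fibrations form at most one deformation class.
The special fibrations form at most one deformation class, and they can exist only if $4\mid m+s$.
\end{thm}

\begin{proof}
Let $M$ be an irreducible component of the stack of admissible data.
Let $r$ be the codimension of its image in $\cS$, and let $h=h^1(\cA)$ at its general point.
Locally on $\cS$ the cohomology of $\cA$ is computed by a map of vector bundles $\mathcal K^0\to\mathcal K^1$.
The admissible data are open in its kernel, which is cut out of $\mathcal K^0$ by $\operatorname{rank}\mathcal K^1$ equations.
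So $\dim M\ge\dim\cS+\chi(\cA)$.
Since also $\dim M\le\dim\cS-r+\chi(\cA)+h$, we get
\begin{equation}\label{rh}
r\le h.
\end{equation}

The data with $H^1(\cA)=0$ form an open subset of a vector bundle over an open subset of $\cS$.
So at most one component has $h=0$, and it is not special.
We show that a component with $h>0$ is special and is unique.

We will use that $h^1$ of a bundle on $\CP^1$ is at most $h^1$ of any subsheaf of full rank.
The monomial $y_iy_jy_l$ maps a line bundle of degree $d_i+d_j+d_l+m-2s$ to $\cA$.
For $y_1y_2y_3$ this degree is $\delta$.
There are three cases for the general point of $M$.

\emph{Case 1: $y_1$ is not tangent, and $y_1=y_2=0$ does not lie on $\cC$.}
The seven cubic monomials not divisible by $y_3^2$ span a subsheaf of $\cA$ of full rank.
All have degree at least $\delta$, except for $y_2^3$ and $y_2^2y_3$, which have degree at least $\delta-u$.
So $0<h\le2(u-\delta-1)<2(u-1)\le r$, which contradicts \eqref{rh}.

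In the other two cases we choose a section $\Gamma$ and put
\[\Phi=(-g_0-1)_++(-g_1-1)_++(-g_2-1)_+.\]

\emph{Case 2: $y_1$ is not tangent, and $\Gamma=\{y_1=y_2=0\}$ lies on $\cC$.}
The subsheaf of $\cA$ vanishing to order at least $3$ on $\Gamma$ contains $S^3W(-2b)$ with full rank.
Only $y_2^3$ can contribute to its $h^1$, so
\[h\le\Phi+(u-\delta-1)_+,\qquad r\ge\gamma-1+(u-1)_+.\]
If $\Phi=0$, then Lemma~\ref{codim}(a) contradicts \eqref{rh} as in Case 1.

\emph{Case 3: $y_1$ is tangent.}
Let $\Gamma$ be the section of tangency, so that $\ell$ is spanned by $y_1$.
The subsheaf vanishing to order at least $4$ contains $y_1^2V_2(-2b)$ with full rank.
This has no $H^1$, and $g_3\ge\delta$.
So
\[h\le\Phi,\qquad r\ge\gamma-1.\]

In both cases \eqref{rh} gives $\Phi>0$ and $\Phi\ge\gamma-1$.
We now evaluate $\Phi$, using $2s<b$.

Suppose first that $g_0\ge0$, so that $\gamma\le b/3$.
Averaging the two bounds for $g_2$ in \eqref{degrees} with weights $\frac13$ and $\frac23$ gives $g_2\ge b-\gamma-\frac43s>0$.
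So $\Phi=2\gamma+\nu-b-1$.
This is less than $\gamma-1$, because $\gamma+\nu\le b/3+s<b$.
We have a contradiction.

Hence $g_0<0$, so that $\gamma>b/3>\frac23s$.
By \eqref{reduced} we have $b\ge2\gamma+\nu$.
Then \eqref{degrees} gives
\[g_2\ge\max(\gamma-\nu,\ \gamma+2\nu-2s)\ge\gamma-\tfrac23s>0.\]
So $\Phi=3\gamma-b-1=(\gamma-1)-(b-2\gamma)$.
The inequality $\Phi\ge\gamma-1$ forces $b=2\gamma$, and $M$ is special.
Moreover all the estimates are equalities.
In Case 2 this requires $u\le1$, since $\delta\ge1$.
So $r=\gamma-1$ in both cases.

The image of $M$ is covered by triples having a section with $\tau'=\tau$ and $\gamma=b/2$.
By the proof of Lemma~\ref{codim}(b), these triples with their sections form an irreducible stack of dimension $\dim\cS-(\gamma-1)$.
So the image of $M$ is dense in the image of this stack.
Over a dense open subset of that image the spaces $H^0(\cA)$ form a vector bundle, and admissibility is open.
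Hence $M$ is unique.
\end{proof}

\subsection{The Two Classes as Symplectic Sums}
Now suppose that $m+s=4k$, with $k\ge3$ and $1\le s\le2k-1$.
We construct a member of each class from the same pair $(E,D)$ of Section~\ref{twisting}.

Take $s$ general clusters, and a general quartic $\varphi$ through them with $a_3=0$.
Such quartics form an extension of $\OO(2k)$ by $\cQ$, which is $\ge4$.
On the fiber through a cluster at $x=x_0\neq 0$, the quartic restricts to $c\,(x-x_0)^3(x+3x_0)$.
So $C$ is smooth at the extra base point $x=-3x_0$.
There are no other base points besides the clusters, and the linear system is not composed with a pencil.
By Bertini's theorems, $\varphi$ is good and $C$ is irreducible.

Factor $c=c_+c_-$ with even degrees $d_\pm$, in one of two ways:
\[\text{type I: }\ (d_+,d_-)=\begin{cases}(k,k)&k\text{ even}\\ (k-1,k+1)&k\text{ odd}\end{cases}
\qquad\qquad\text{type II: }\ (d_+,d_-)=(0,2k).\]
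Let $R$ be the ruled surface with fiber coordinates $v_\pm$ of bidegrees $(-d_\pm,1)$.
The form $\sigma=c_+v_++c_-v_-$ has bidegree $(0,1)$.
It defines a section $\Delta'$ of square $2k$, parametrized by $(v_+,v_-)=(c_-,-c_+)$.
The form $-v_+v_-$ restricts to $c$ on $\Delta'$.

For $j=0,1,2$, every form of degree $(10-2j)k$ on $\Delta'$ is the restriction of a form of bidegree $(-2k,6-j)$ on $R$.
This is clear in type II, where $c_+$ is a constant.
In type I, the ideal $(c_+,c_-)$ contains all forms of degree at least $2k-1$.
By induction its $i$th power contains all forms of degree at least $2k-1+(i-1)(k+1)$, and for $i=6-j$ this bound is at most $(10-2j)k$.

Choose lifts $\tilde a_j$ of the $a_j$.
Blow up $R\times\mathbb C$ along $\Delta'\times\{0\}$, and let $\eps$ be the coordinate on $\mathbb C$.
The exceptional divisor is $\FF_{2k}$, with $x=\sigma/\eps$, and it meets $R$ along $\Delta=\Delta'$.
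Consider the proper transform of the divisor
\begin{equation}\label{branch}
-v_+v_-\sigma^4+\eps^2\tilde a_2\sigma^2+\eps^3\tilde a_1\sigma+\eps^4\tilde a_0=0.
\end{equation}
It meets $\FF_{2k}$ in $C$ and meets $R$ in the two disjoint sections $v_+v_-=0$.
It is transverse to the double curve.

Near each cluster, $(t,x,\eps)$ are local coordinates, and we use them to extend the cluster to small $\eps$.
Requiring \eqref{branch} to lie in the cluster ideals is a system of affine linear equations in the $\tilde a_j$, depending holomorphically on $\eps$.
At $\eps=0$ it has a solution.
Its linear part is surjective there, because the restrictions to $\Delta'$ are surjective and $H^1(\cQ)=0$.
So we can let the $\tilde a_j$ vary holomorphically with $\eps$ so that the clusters persist.

The class of the divisor is even.
Take the double cover and resolve the $s$ families of simple elliptic singularities.
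Over a small disk we get a smooth threefold $\cX$ whose central fiber is $E\cup_DY$, with normal crossings.
Here $Y=\{w^2=-v_+v_-\}$ is a ruled surface containing $D$ as a bisection of square $4k$.

Since $K_Y+D$ is numerically $k-2$ times a fiber, $K_Y+\frac43D$ is ample.
The class $K_{\cX}-\frac13Y$ restricts to this class on $Y$ and to $H$ on $E$.
So it is relatively ample, and it makes $\cX$ a K\"ahler degeneration whose general fiber carries its canonical form.

Write $X_{\rm I}$ and $X_{\rm II}$ for the general fibers in the two types.
They are genus $2$ fibrations with ample canonical class, and
\[c_1^2=(K_E+D)^2=8k-8-s,\qquad \chi_h=(3k-s)+1+(k-2)=4k-s-1.\]
So they have the required invariants $m$ and $s$.

In type II, every form of bidegree $(-2k,6)$ is divisible by $v_-$.
The section $v_-=0$ has square $-2k$, lies in the branch curve and misses the clusters.
It lifts to a section of $X_{\rm II}$ of square $-k$, on which $\omega_{X/\CP^1}^{\otimes2}$ has degree $2k$.
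Its image in $\cC$ has $\gamma=2k=b/2$, so $X_{\rm II}$ is special.

In type I, both sections $v_\pm=0$ meet the irreducible curve $C$.
So the curve of Weierstrass points in the central fiber is reduced and connected.
In $X_{\rm I}$ it is then smooth and connected, and contains no section.
Hence $X_{\rm I}$ is not special.
By Theorem~\ref{classes} there are exactly two deformation classes, represented by $X_{\rm I}$ and $X_{\rm II}$.

\begin{thm}\label{same}
The surfaces $X_{\rm I}$ and $X_{\rm II}$ are symplectomorphic for their canonical forms.
\end{thm}

\begin{proof}
For a line bundle $\Lambda$ of degree zero on $D$, the evaluation map embeds $D$ as a bisection of the ruled surface $Y_\Lambda=\mathbb P(p_*\Lambda)$.
We have $\det p_*\Lambda=\OO(-k)$ and $\omega_{D/\CP^1}=p^*\OO(k)$.
By adjunction the normal bundle of $D$ in $Y_\Lambda$ is $\Lambda^2\otimes p^*\OO(2k)$.
Therefore
\[N_{D/E}\otimes N_{D/Y_\Lambda}\cong\Lambda^2.\]

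The surface $Y$ has fiber coordinates $\xi_\pm$ with $v_\pm=\pm\xi_\pm^2$, and $\xi_-$ vanishes on $D$ exactly at the ramification points over the zeros of $c_+$.
So $Y=Y_\Lambda$, where $\Lambda$ is the bundle of this divisor twisted by $p^*\OO(-d_+/2)$.
In type II this bundle is trivial.
In type I it is a point $\eta$ of order $2$ in
\[\operatorname{Pic}^0(D)=H^1(D;\RR)/H^1(D;\ZZ).\]
In both types the gluing datum uses a holomorphic trivialization of $\Lambda^2$, which is unique up to a constant.

By Theorem~\ref{flexible} there is a class $\kappa\in G$ such that $\kappa/2$ represents $\eta$.
Let $\Lambda_\mu$ be the flat bundle represented by $\mu\kappa/2$, for $0\le\mu\le1$.
The pairs $(Y_{\Lambda_\mu},D)$ form a smooth family from type II to type I.
They carry K\"ahler forms in the ample class $K+\frac43D$, which we choose to match the given forms at the ends.
We also join the two K\"ahler forms on $E$ linearly.

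Continue the holomorphic trivialization of $\Lambda_0^2$ along this path.
The bundle $\Lambda_\mu^2$ is the trivial bundle with connection $d+2\pi i\mu\alpha$, where $\alpha$ is a closed form representing $\kappa$.
So at $\mu=1$ the continued trivialization differs from the holomorphic one by a map $D\to U(1)$ of class $\pm\kappa$.
Since $\kappa\in G$, a loop of pairs based at $(E,D)$ removes this difference.
We have joined the two central fibers by a path of gluing data, and Proposition~\ref{sum} applies.
\end{proof}

\subsection{The Classification}
\begin{proof}[Proof of Theorem~\ref{main}]
Clearly (iii) implies (ii), and (ii) implies (i).
Both surfaces have negative signature $c_1^2-8\chi_h$.
So a homeomorphism preserves the orientation, and hence preserves $\chi_h$ and $c_1^2$.
We may therefore assume that $X$ and $X'$ have the same $m$ and $s$, with $s<m$.

If $s=0$, then Noether's inequality gives $p_g=\chi_h-1$ and $c_1^2=2p_g-4$.
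By Theorem~\ref{noether}, (i) implies (iii).

If $s\ge1$, we show that (iii) always holds.
When the two fibrations lie in the same deformation class, this follows from the deformation invariance of the canonical form.
Otherwise Theorem~\ref{classes} gives $m+s=4k$.
Here $k\ge3$ because $m\ge8$, and $s\le2k-1$ because $s<m$.
So $X$ and $X'$ are deformation equivalent to $X_{\rm I}$ and $X_{\rm II}$ in some order, and Theorem~\ref{same} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{all}]
Since $b_1=0$, we have $c_1^2<\frac83(\chi_h-4)<3\chi_h-10=3p_g-7$.
By Theorem~\ref{xiao} each surface has a pencil of genus $2$ curves $F$, and the pencil is rational because $b_1=0$.
If it had a base point, adjunction would give $F^2=K\cdot F=1$, and the Hodge index theorem would give $c_1^2\le1$.
This contradicts Noether's inequality.
So each surface has a genus $2$ fibration over $\CP^1$, and Theorem~\ref{main} applies.
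\end{proof}

\begin{remark}
New behavior begins on the next line $c_1^2=3\chi_h-5$, where $\delta=0$.
For even $m=s$, take $V_1=\OO(m/2)^2$ and the equations
\[x_0x_1=\tau y,\qquad w^2=y\,(x_0^4+x_1^4+ay^2),\]
with general forms $\tau$ and $a$ of degrees $m$ and $2m$.
The branch curve splits off the two disjoint sections $y=0$, and a square root of $y$ defines a connected unramified double cover.
A classification beyond our sector must therefore take the fundamental group into account.
\end{remark}

\begin{remark}
Our results concern holomorphic fibrations.
The positive factorizations of \cite{Na} reach the line $c_1^2=5.5\chi_h-3$, and we do not decide whether homeomorphic simply connected minimal genus $2$ Lefschetz fibrations with $b^+>1$ are always diffeomorphic.
Theorem~\ref{same} shows that an invariant separating two such manifolds cannot simply detect whether the monodromy is transitive on the Weierstrass points.
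\end{remark}

\end{document}
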